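\documentclass{amsart}

\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Af}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\FF}_{q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
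\DeclareMathOperator{\Sw}{Sw}

\begin{document}

\title[Class groups of large rank in given degree]{Global function fields of given degree \\ whose class groups have \\ arbitrarily large \(n\)-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any finite field \(\FF_{q}\) and any integers \(d, n \ge 2\), we prove that the \(n\)-rank of the class group is unbounded among the extensions of \(\FF_{q}(T)\) of degree \(d\). More precisely, we obtain \(n\)-rank at least a constant times \(g/\log g\), where \(g\) is the genus, in extensions with Galois group \(S_{d}\) and with any prescribed decomposition of the infinite place. No coprimality condition is imposed on \(q\), \(d\), and \(n\). We also prove that, if \(G\) is the group of a geometric Galois extension of \(\FF_{q}(T)\), then every finite \(G\)-module with trivial coinvariants is a quotient of the class group of infinitely many such extensions.
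\end{abstract}

\maketitle

\section{Introduction}

Which finite abelian groups are contained in the class group of a global field of given degree? For a finite abelian group \(A\), let \(\rk_{n} A\) be the largest \(r\) such that \(A\) contains \((\ZZ/n\ZZ)^{\oplus r}\). Nagell showed that, for every \(n\), infinitely many imaginary quadratic fields have a class group of \(n\)-rank at least \(1\) \cite{Nagell1922}. Yamamoto raised this bound to \(2\) and obtained the bound \(1\) for real quadratic fields \cite{Yamamoto1970}. Nakano obtained \(r_{2} + 1\) for number fields of any signature \((r_{1}, r_{2})\) and degree at least \(2\) \cite{Nakano1985}. Much more is expected to be true.

\begin{conjecture}\label{conj:unbounded}
Let \(E\) be a global field, and let \(d, n \ge 2\) be integers. Then the \(n\)-rank of the class group of \(K\) is unbounded as \(K\) runs over the separable extensions of \(E\) of degree \(d\).
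\end{conjecture}

For number fields this is a folklore conjecture; see \cite[Conjecture~1.1]{GillibertLevin2018} for \(E = \QQ\) and \cite[Conjecture~1.1]{BiluGillibert2018} in general. For a function field \(K\), the class group means the group \(\Cl^{0}(K)\) of divisor classes of degree zero. Genus theory proves the conjecture when \(n\) divides \(d\).

The constructions above have counterparts over \(\FF_{q}(T)\). Friesen treated real quadratic function fields \cite{Friesen1992}. Under various coprimality assumptions, Pacelli \cite{Pacelli2004} and Lee and Pacelli \cite{LeePacelli2005, LeePacelli2006} constructed fields of degree \(d\) with a single infinite place, reaching \(n\)-rank \(d - 1\) and later \(d\). For certain decompositions of the infinite place with unit rank \(r\), Lee obtained \(n\)-rank \(d - r - 1\) \cite{Lee2009}. As for number fields, these ranks are bounded in terms of the degree.

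Two other approaches give larger ranks. The first is the work on the Cohen--Lenstra--Martinet heuristics by Ellenberg, Venkatesh, and Westerland \cite{EVW2016}, Liu, Wood, and Zureick-Brown \cite{LWZB2024}, and Landesman and Levy \cite{LandesmanLevy2025}. For a finite group \(G\) and a finite \(G\)-module \(M\) of order prime to \(|G|\), it determines the average number of surjections onto \(M\) from the class groups of \(G\)-extensions. Here \(q\) must be prime to \(|G||M|\) and large in terms of \(G\) and \(M\), so these results do not give unbounded ranks over a fixed finite field. The second is due to Setayesh and Tsimerman \cite{SetayeshTsimerman2020}. They showed that the hyperelliptic curves
\[
y^{2} = x^{p^{k}} - x
\]
over \(\FF_{p}\) have, for suitable \(k\), class groups of \(\ell\)-rank of order \(g/\log g\), where \(g\) is the genus and \(\ell \ne p\) is prime. This is the earlier result closest to ours. It concerns one family of quadratic fields, whose Frobenius eigenvalues are explicit Gauss sums.

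In this paper we treat every degree, every \(n\), and every finite field. An extension of \(\FF_{q}(T)\) is called geometric if it is finite and separable and its constant field is \(\FF_{q}\). Our main result is the following.

\begin{theorem}\label{thm:main}
Let \(q\) be a prime power, let \(d, n \ge 2\) be integers, and let \((e_{1}, f_{1}), \dots, (e_{s}, f_{s})\) be pairs of positive integers with \(\sum e_{i}f_{i} = d\). Then there exist a constant \(c > 0\) and geometric extensions \(K/\FF_{q}(T)\) of degree \(d\) and of arbitrarily large genus \(g\) with the following properties.
\begin{enumerate}[label=\textrm{(\roman*)}]
\item The Galois closure of \(K/\FF_{q}(T)\) has Galois group \(S_{d}\).
\item The places of \(K\) above \(\infty\) have ramification indices and residue degrees \((e_{1}, f_{1}), \dots, (e_{s}, f_{s})\).
\item Both \(\Cl^{0}(K)\) and the ideal class group of the integral closure of \(\FF_{q}[T]\) in \(K\) have \(n\)-rank at least \(cg/\log g\).
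\end{enumerate}
\end{theorem}

The integer \(n\) may be divisible by any power of the characteristic. The quantity \(g/\log g\) corresponds to \(\log D/\log\log D\) for a number field of discriminant \(D\). This is the size that genus theory gives when \(n \mid d\), and Brumer and Silverman asked whether it is always an upper bound \cite{BrumerSilverman1996}.

\begin{corollary}\label{cor:conjecture}
Conjecture~\ref{conj:unbounded} holds for every global function field \(E\).
\end{corollary}

\begin{proof}
Let \(\FF_{q}\) be the constant field of \(E\). For a sufficiently large prime \(m > dn\), the field \(E\) has a place of degree \(m\), and by the Riemann--Roch theorem this place is the polar divisor of some \(T \in E\). Thus \([E:\FF_{q}(T)] = m\). Let \(K\) be as in Theorem~\ref{thm:main}. Since \(m\) is prime to \(d\), the compositum \(KE\) has constant field \(\FF_{q}\), degree \(d\) over \(E\), and degree \(m\) over \(K\). Since \(m\) is prime to \(n\), the map \(\Cl^{0}(K) \to \Cl^{0}(KE)\) is injective on the \(n\)-torsion.
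\end{proof}

Theorem~\ref{thm:main} comes from a statement about an arbitrary covering of the projective line that is unramified at infinity. For an extension \(K/\FF_{q}(t)\) and a polynomial \(h \in \FF_{q}[T]\), let \(K_{h}\) be the base change of \(K\) to \(\FF_{q}(T)\) given by \(t = h(T)\).

\begin{theorem}\label{thm:base-change}
Let \(K^{(1)}, \dots, K^{(m)}\) be geometric extensions of \(\FF_{q}(t)\) of degree at least \(2\) that are unramified at \(\infty\), and let \(n \ge 2\). Then there exist a constant \(c > 0\) and monic separable additive polynomials \(h \in \FF_{q}[T]\) of arbitrarily large degree such that
\[
\rk_{n} \Cl^{0}\bigl(K^{(i)}_{h}\bigr) \ge c\,\frac{\deg h}{\log \deg h}
\qquad (1 \le i \le m).
\]
\end{theorem}

For Galois extensions, the same argument controls the module structure.

\begin{theorem}\label{thm:modules}
Let \(G\) be the Galois group of a geometric Galois extension of \(\FF_{q}(T)\), and let \(M\) be a nonzero finite \(G\)-module whose group of coinvariants \(M_{G}\) is trivial. Then there exist a constant \(c > 0\) and geometric Galois extensions \(L/\FF_{q}(T)\) with group \(G\) and of arbitrarily large genus \(g\) that admit a \(G\)-equivariant surjection
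\[
\Cl^{0}(L) \longrightarrow M^{\oplus r}, \qquad r \ge cg/\log g.
\]
\end{theorem}

Here \(q\), \(|G|\), and \(|M|\) may have common factors. When \(|M|\) is prime to \(|G|\), the condition \(M_{G} = 0\) is necessary, because \(\sum_{\sigma \in G}\sigma\) annihilates \(\Cl^{0}(L)\). Theorem~\ref{thm:modules} is an existence statement: the fields we construct are sparse, and we obtain no information on averages. Our method uses positive characteristic in an essential way, and it says nothing about Conjecture~\ref{conj:unbounded} for number fields.

We now outline the proof. Let \(p\) be the characteristic, and consider the base change \(t = T^{q^{k}} - T\). We treat each prime divisor \(\ell\) of \(n\) separately.

For \(\ell \ne p\), the cohomology of the new curve decomposes according to the additive characters of \(\FF_{q^{k}}\), and Frobenius permutes the summands in about \(q^{k}/k\) orbits. Such decompositions were used by Ulmer \cite{Ulmer2007} and by Pries and Ulmer \cite{PriesUlmer2016} to produce zeros of \(L\)-functions of high order, and the curves of \cite{SetayeshTsimerman2020} arise from the same base change. For a general covering, the eigenvalues on the summands are not known. However, the summands are the fibers of a single constructible sheaf that does not depend on \(k\). Hence, for suitable \(k\), the \(k\)-th power of Frobenius is trivial on a positive proportion of them, and each orbit of such summands gives a rational class.

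For \(\ell = p\), there is no such decomposition. Instead, the cohomology is free over the group algebra, as in the work of Crew \cite{Crew1984} and Nakajima \cite{Nakajima1985} on the Deuring--Shafarevich formula. We deduce that the Jordan blocks of Frobenius are short, which gives many classes of order \(p\). We then show that a further base change of bounded degree removes almost all obstructions to lifting these classes to order \(p^{e}\).

The two cases occupy Sections~\ref{sec:prime-to-p} and~\ref{sec:p-part}, and they are combined in Section~\ref{sec:proofs}. Section~\ref{sec:applications} gives applications to class field towers and to tuples of quadratic function fields.

\section{Notation}\label{sec:notation}

\subsection{Integers and groups}

Throughout, \(q\) is a power of the prime \(p\). For a positive integer \(m\), we write \(m_{p}\) for the largest power of \(p\) dividing \(m\). The cardinality of a finite set \(S\) is \(|S|\).

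For an abelian group \(H\) with an automorphism \(\varphi\), we put
\[
H^{\varphi} = \ker(\varphi - 1), \qquad H_{\varphi} = H/(\varphi - 1)H.
\]
For a finite-dimensional \(\FF_{p}\)-vector space \(V\), we put
\[
\Gamma(V) = \Sym(V)/(v^{p} : v \in V).
\]
Tensor products of \(\FF_{p}\)-vector spaces are taken over \(\FF_{p}\).

\subsection{Fields and Galois modules}

We put \(F = \FF_{q}(t)\) and fix a separable closure \(F^{s} \supseteq \Fbar\). A Galois module is a discrete \(\Gal(F^{s}/F)\)-module. We call \(\Gal(F^{s}/\Fbar F)\) the geometric Galois group. The automorphism \(a \mapsto a^{q}\) of \(\Fbar\) is denoted by \(\varphi\), and the trace from \(\FF_{q^{k}}\) to \(\FF_{p}\) by \(\Tr_{k}\).

\subsection{Sheaves and cohomology}

For a scheme \(X\) over a finite subfield of \(\Fbar\), we write \(\overline{X}\) for its base change to \(\Fbar\). Cohomology is \'etale cohomology. If \(X\) and the sheaf are defined over \(\FF_{q}\), then \(\varphi\) acts on the cohomology of \(\overline{X}\).

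A finite Galois module that is unramified on a dense open subset \(U\) of the \(t\)-line is identified with a locally constant sheaf on \(U\). For a geometric point \(x\) of a curve, \(I_{x}\) denotes an inertia group at \(x\).

\section{Preliminaries}\label{sec:preliminaries}

This section contains the standard facts that we quote and three elementary lemmas.

\subsection{Cohomology of curves}

We use the following results.
\begin{enumerate}[label=\textrm{(E\arabic*)}]
\item\label{E:constructible} If \(f\) is a morphism of varieties and \(\cF\) is a constructible sheaf of finite abelian groups, then the sheaves \(R^{i}f_{!}\cF\) are constructible, and their formation commutes with base change \cite[Exp.~XVII, \S5]{SGA4}.
\item\label{E:cd} If \(\cF\) is a constructible sheaf of \(p\)-groups on a curve \(X\) over \(\Fbar\), then \(H^{i}_{c}(X, \cF) = 0\) for \(i \ge 2\) \cite[Exp.~X, Corollaire~5.2]{SGA4}.
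\item\label{E:euler} Let \(U \subsetneq \PP^{1}\) be a dense open subset over \(\Fbar\), let \(\ell \ne p\) be a prime, and let \(M\) be a finite locally constant sheaf of \(\ell\)-groups on \(U\). Then \(H^{2}_{c}(U, M) \cong M_{\pi_{1}(U)}(-1)\). If \(\ell M = 0\), then the Grothendieck--Ogg--Shafarevich formula reads
\[
\chi_{c}(U, M) = \bigl(2 - |\PP^{1} \setminus U|\bigr)\dim M - \sum_{x \notin U}\Sw_{x}(M),
\]
where \(\Sw_{x}(M) \ge 0\) is the Swan conductor \cite[Chapter~V, \S2]{Milne1980}.
\item\label{E:cft} Let \(X\) be a smooth projective geometrically connected curve over \(\FF_{q}\) with function field \(K\). For a finite abelian group \(\Lambda\), unramified class field theory gives an isomorphism
\[
H^{1}(\overline{X}, \Lambda)^{\varphi} \cong \Hom\bigl(\Cl^{0}(K), \Lambda\bigr),
\]
which is functorial in \(\Lambda\) and compatible with the automorphisms of \(X\) \cite[Chapter~VI]{Serre1988}.
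\end{enumerate}

\begin{lemma}\label{lem:boundary}
Let \(j\colon U \to \Af^{1}\) be a dense open subset over \(\Fbar\), and let \(S\) be a finite locally constant sheaf on \(U\). Then there are exact sequences
\begin{gather}
\bigoplus_{x \in \PP^{1} \setminus U} S^{I_{x}} \longrightarrow H^{1}_{c}(U, S) \longrightarrow H^{1}(U, S), \label{eq:boundary-all}\\
0 \longrightarrow H^{0}(U, S) \longrightarrow S^{I_{\infty}} \longrightarrow H^{1}_{c}(\Af^{1}, j_{*}S) \longrightarrow H^{1}(U, S). \label{eq:boundary-infinity}
\end{gather}
\end{lemma}

\begin{proof}
Let \(\cF\) be the direct image of \(S\) on \(\PP^{1}\); its stalk at \(x\) is \(S^{I_{x}}\). By the Leray spectral sequence, \(H^{1}(\PP^{1}, \cF)\) injects into \(H^{1}(U, S)\). It remains to write down the long exact sequences of \(\cF\) for the open subsets \(U\) and \(\Af^{1}\) of \(\PP^{1}\).
\end{proof}

\subsection{Ranks of finite abelian groups}

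Let \(A\) be a finite abelian group. Then \(\rk_{n} A\) is the minimum of \(\rk_{\ell^{e}} A\) over the prime powers \(\ell^{e}\) exactly dividing \(n\). By decomposing \(A\) into cyclic groups, we see that
\begin{equation}\label{eq:rank}
\rk_{\ell^{e}} A = \dim_{\FF_{\ell}} \operatorname{im}\bigl(\Hom(A, \ZZ/\ell^{e}\ZZ) \to \Hom(A, \ZZ/\ell\ZZ)\bigr),
\end{equation}
where the map is reduction modulo \(\ell\). Dividing \(A\) by a subgroup generated by \(s\) elements lowers \(\rk_{n} A\) by at most \(s\).

\subsection{A count of eigenvalues}

\begin{lemma}\label{lem:eigenvalues}
Let \(V\) and \(H\) be finite-dimensional \(\FF_{p}\)-vector spaces with automorphisms denoted by \(\varphi\), and put \(\rho = \dim H\). Let \(I\) be the augmentation ideal of the group algebra \(\FF_{p}[V]\).
\begin{enumerate}[label=\textrm{(\roman*)}]
\item There is a \(\varphi\)-equivariant isomorphism \(\bigoplus_{j} I^{j}/I^{j + 1} \cong \Gamma(V)\).
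\item The algebraic multiplicity of the eigenvalue \(1\) of \(\varphi\) on \(H \otimes \Gamma(V)\) is a sum of nonnegative terms indexed by the orbits of \(\varphi\) on the set \(V\). An orbit of length \(e\) contributes at most \(\rho e_{p}\), with equality if \(\varphi^{e} = 1\) on \(H\).
\end{enumerate}
\end{lemma}

\begin{proof}
The map \(v \mapsto [v] - 1\) identifies \(V\) with \(I/I^{2}\), and \(([v] - 1)^{p} = 0\). This gives a surjection from \(\Gamma(V)\) onto the graded algebra, and both have dimension \(|V|\). This proves (i).

By (i), we may replace \(\Gamma(V)\) in (ii) by the permutation module \(\FF_{p}[V]\). On the summand of \(H \otimes \FF_{p}[V]\) given by an orbit of length \(e\), the characteristic polynomial of \(\varphi\) is \(\prod_{\gamma}(X^{e} - \gamma)\), where \(\gamma\) runs over the \(\rho\) eigenvalues of \(\varphi^{e}\) on \(H\). The multiplicity of \(1\) as a root of \(X^{e} - \gamma\) is \(e_{p}\) if \(\gamma = 1\), and \(0\) otherwise.
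\end{proof}

\subsection{A criterion for the existence of a surjection}

\begin{lemma}\label{lem:surjection}
Let \(G\) be a finite group, and let \(C\) and \(M\) be finite \(G\)-modules. Suppose that, for each surjection \(\lambda\colon M \to S\) onto a simple \(G\)-module, the group
\[
\{\lambda \circ f : f \in \Hom_{G}(C, M)\}
\]
has order at least \(Q\). Then \(M^{\oplus r}\) is a quotient of \(C\) whenever
\[
\sum_{S} |\Hom_{G}(M, S)|^{r} \le Q,
\]
where \(S\) runs over the isomorphism classes of simple quotients of \(M\).
\end{lemma}

\begin{proof}
Choose \(f_{1}, \dots, f_{r} \in \Hom_{G}(C, M)\) uniformly and independently at random. If \((f_{1}, \dots, f_{r})\) is not surjective, then its image lies in a maximal submodule of \(M^{\oplus r}\). Hence \(\sum_{i}\lambda_{i} \circ f_{i} = 0\) for some \(S\) and some nonzero tuple \((\lambda_{i}) \in \Hom_{G}(M, S)^{\oplus r}\). For a fixed tuple, some \(\lambda_{i}\) is surjective, so this event has probability at most \(1/Q\). There are fewer than \(Q\) such tuples.
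\end{proof}

\section{Construction of the coverings}\label{sec:construction}

For \(k \ge 1\), put
\[
\Omega_{k} = \{\omega \in F^{s} : \omega^{q^{k}} - \omega = t\}.
\]
The additive group \(\FF_{q^{k}}\) acts simply transitively on \(\Omega_{k}\). We say that \(f\colon \Omega_{k} \to \FF_{p}\) is an affine function with slope \(a \in \FF_{q^{k}}\) if
\[
f(\omega + \alpha) = f(\omega) + \Tr_{k}(a\alpha)
\qquad (\omega \in \Omega_{k},\ \alpha \in \FF_{q^{k}}).
\]
An element \(\sigma \in \Gal(F^{s}/F)\) sends such a function to an affine function with slope \(\sigma(a)\).

If \(k \mid k'\), then \(\omega \mapsto \sum_{0 \le i < k'/k}\omega^{q^{ki}}\) is a Galois-equivariant affine surjection \(\Omega_{k'} \to \Omega_{k}\), whose linear part is the trace from \(\FF_{q^{k'}}\) to \(\FF_{q^{k}}\). These maps are compatible with composition. We use them to regard functions on \(\Omega_{k}\) as functions on \(\Omega_{k'}\); this does not change slopes.

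By a slope space we mean a finite \(\FF_{p}\)-subspace \(W \subseteq \Fbar\) with \(\varphi(W) = W\). Choose \(k\) with \(W \subseteq \FF_{q^{k}}\), and let \(P_{W}\) be the algebra generated by the affine functions on \(\Omega_{k}\) with slope in \(W\). As a Galois module it does not depend on \(k\). It is the algebra of all \(\FF_{p}\)-valued functions on \(\Omega_{k}/W^{\perp}\), where \(W^{\perp} \subseteq \FF_{q^{k}}\) is the orthogonal complement for the trace form.

The polynomial \(u(X) = \prod_{\alpha \in W^{\perp}}(X - \alpha)\) is additive and has coefficients in \(\FF_{q}\). We can therefore write
\[
X^{q^{k}} - X = h_{W}\bigl(u(X)\bigr)
\]
with a monic separable additive polynomial \(h_{W} \in \FF_{q}[T]\) of degree \(|W|\). The map \(u\) identifies \(\Omega_{k}/W^{\perp}\) with the set of roots of \(h_{W}(T) = t\). Thus
\[
h_{W}\colon \Af^{1} \longrightarrow \Af^{1}
\]
is the finite \'etale covering with \((h_{W})_{*}\FF_{p} = P_{W}\). It is totally ramified at \(\infty\). Over \(\Fbar\), it is Galois with group
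\[
A_{W} = \FF_{q^{k}}/W^{\perp} = \Hom(W, \FF_{p}).
\]
If \(W \subseteq W'\), then the inclusion \(P_{W} \subseteq P_{W'}\) defines a morphism between the two coverings. For an open subset \(U \subseteq \Af^{1}\), we put \(U_{W} = h_{W}^{-1}(U)\). For an extension \(K/F\), we write \(K_{W}\) for \(K_{h_{W}}\).

\begin{lemma}\label{lem:base-change}
Let \(W\) be a slope space.
\begin{enumerate}[label=\textrm{(\roman*)}]
\item Let \(M\) be a finite Galois module unramified on \(U\) and at \(\infty\). Then \(\pi_{1}(\overline{U}_{W})\) and \(\pi_{1}(\overline{U})\) have the same image in the automorphism group of \(M\).
\item Let \(K/F\) be a geometric extension of degree \(d \ge 2\) and genus \(g_{K}\), unramified at \(\infty\). Then \(K_{W}/\FF_{q}(T)\) is a geometric extension of degree \(d\), and its genus \(g\) satisfies
\[
g - 1 + d = |W|\,(g_{K} - 1 + d).
\]
The place \(T = 0\) decomposes in \(K_{W}\) in the same way as \(t = 0\) does in \(K\).
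\end{enumerate}
\end{lemma}

\begin{proof}
The extension \(\Fbar(T)/\Fbar(t)\) is totally ramified at \(\infty\), so it is linearly disjoint from every extension unramified there. This gives (i) and the first assertion of (ii). Since \(h_{W}\) is \'etale over the branch locus of \(K\), the base change multiplies the degree of the different by \(|W|\), and the Riemann--Hurwitz formula gives the genus. Finally, \(h_{W}(0) = 0\) and \(h_{W}'(0) \ne 0\), so that \(\FF_{q}((T)) = \FF_{q}((t))\).
\end{proof}

For \(j \ge 0\), let \(P_{W}^{j}\) be the span of the products of at most \(j\) affine functions with slope in \(W\). Thus \(P_{W}^{0} = \FF_{p}\). We put \(P_{W}^{-1} = 0\) and
\[
\gr_{W}^{j} = P_{W}^{j}/P_{W}^{j - 1}, \qquad \gr_{W} = \bigoplus_{j \ge 0}\gr_{W}^{j}.
\]

\begin{lemma}\label{lem:filtration}
The geometric Galois group acts trivially on the algebra \(\gr_{W}\). Taking slopes identifies \(\gr_{W}^{1}\) with \(W\), and this identification extends to a \(\varphi\)-equivariant surjection \(\Gamma(W) \to \gr_{W}\). If \(W \subseteq W'\), then \(\gr_{W} \to \gr_{W'}\) is injective.
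\end{lemma}

\begin{proof}
The algebra \(\gr_{W}\) is generated by \(\gr_{W}^{1} = W\), and every function satisfies \(f^{p} = f\). This proves the first two assertions. The surjection \(\Omega_{k}/W'^{\perp} \to \Omega_{k}/W^{\perp}\) has an \(\FF_{p}\)-affine section. Composing functions with this section shows that \(P_{W} \cap P_{W'}^{j} = P_{W}^{j}\), which proves the last assertion.
\end{proof}

We can now describe the cohomology classes that we need. Let \(\ell\) be a prime. We call a surjection \(\lambda\colon M \to S\) of finite Galois modules \(\ell\)-admissible if the following conditions hold.
\begin{enumerate}[label=\textrm{(A\arabic*)}]
\item The module \(M\) has \(\ell\)-power order and is unramified at \(\infty\).
\item We have \(\ell S = 0\), and \(S\) is ramified at some place of \(F\).
\end{enumerate}
For such a \(\lambda\), fix a dense open subset \(U \subseteq \Af^{1}\) on which \(M\) is unramified, and put
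\begin{equation}\label{eq:def-s}
s_{W}(\lambda) = \dim_{\FF_{\ell}} \operatorname{im}\Bigl(H^{1}_{c}(\overline{U}_{W}, M)^{\varphi} \longrightarrow H^{1}(\overline{U}_{W}, S)\Bigr).
\end{equation}
Compact supports ensure that these classes define unramified extensions, and their images in \(H^{1}(\overline{U}_{W}, S)\) certify that they are independent. In the next two sections we bound \(s_{W}(\lambda)\) from below.

\section{Classes of order prime to \(p\)}\label{sec:prime-to-p}

In this section, \(\ell \ne p\) and \(\lambda\colon M \to S\) is \(\ell\)-admissible. We write \(U_{k}\) for \(U_{W}\) with \(W = \FF_{q^{k}}\), and we put \(A = A_{W} = \FF_{q^{k}}\).

For \(a \in \FF_{q^{k}}^{\times}\), let \(Y_{a} \to U\) be the covering
\[
z^{p} - z = at,
\]
which is defined over \(\FF_{q^{k}}\). The formula \(z = \sum_{1 \le p^{i} < q^{k}}(aT)^{p^{i}}\) defines a morphism \(U_{k} \to Y_{a}\) over \(\FF_{q^{k}}\). It is the quotient by the subgroup
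\[
A_{a} = \{\alpha \in A : \Tr_{k}(a\alpha) = 0\}.
\]
For a subgroup \(A' \subseteq A\), let \(e_{A'} \in \ZZ[1/p][A]\) be the average over \(A'\), and put
\[
\varepsilon_{a} = e_{A_{a}} - e_{A}.
\]
The element \(\varepsilon_{a}\) is an idempotent that depends only on the coset \(a\FF_{p}^{\times}\), and distinct cosets give orthogonal idempotents. Conjugation by \(\varphi\) sends \(\varepsilon_{a}\) to \(\varepsilon_{a^{q}}\). Since \(\ell \ne p\), these idempotents act on cohomology, and
\begin{equation}\label{eq:summand}
H^{i}_{c}(\overline{Y}_{a}, M) = H^{i}_{c}(\overline{U}, M) \oplus \varepsilon_{a}H^{i}_{c}(\overline{U}_{k}, M),
\end{equation}
compatibly with \(\varphi^{k}\). The same holds for every subquotient of \(M\).

\begin{lemma}\label{lem:nonzero-summand}
For each \(a \in \FF_{q^{k}}^{\times}\), the map
\[
\varepsilon_{a}H^{1}_{c}(\overline{U}_{k}, M) \longrightarrow \varepsilon_{a}H^{1}(\overline{U}_{k}, S)
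\]
is nonzero.
\end{lemma}

\begin{proof}
Let \(N\) be a subquotient of \(M\). By~\ref{E:euler} and Lemma~\ref{lem:base-change}~(i), the group \(H^{2}_{c}(\overline{U}_{k}, N)\) has the same order as its direct summand \(H^{2}_{c}(\overline{U}, N)\). Hence \(\varepsilon_{a}H^{2}_{c}(\overline{U}_{k}, N) = 0\). Taking \(N = \ker\lambda\), we find that
\[
\varepsilon_{a}H^{1}_{c}(\overline{U}_{k}, M) \longrightarrow \varepsilon_{a}H^{1}_{c}(\overline{U}_{k}, S)
\]
is surjective.

Let \(\Sigma\) be the set of geometric points of \(\Af^{1} \setminus U\), and put \(w = \sum_{x \in \Sigma}\Sw_{x}(S)\). The curve \(\overline{Y}_{a}\) is the affine \(z\)-line with \(p|\Sigma|\) points removed. The map to the \(t\)-line is \'etale at these points, and \(S\) is unramified at \(\infty\). Thus~\ref{E:euler} gives
\[
\chi_{c}(\overline{U}, S) = (1 - |\Sigma|)\dim S - w, \qquad
\chi_{c}(\overline{Y}_{a}, S) = (1 - p|\Sigma|)\dim S - pw.
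\]
By~\eqref{eq:summand} and the vanishing of \(H^{0}_{c}\) and \(\varepsilon_{a}H^{2}_{c}\), we obtain
\[
\dim \varepsilon_{a}H^{1}_{c}(\overline{U}_{k}, S) \ge (p - 1)|\Sigma|\dim S.
\]

Now apply~\eqref{eq:boundary-all} to \(\overline{U}_{k}\). The group \(A\) acts simply transitively on the points above each \(x \in \Sigma\). It acts trivially on the term at \(\infty\), because near \(\infty\) the sheaf is the pullback of a locally constant sheaf. Hence the kernel of \(\varepsilon_{a}H^{1}_{c}(\overline{U}_{k}, S) \to \varepsilon_{a}H^{1}(\overline{U}_{k}, S)\) has dimension at most \((p - 1)\sum_{x \in \Sigma}\dim S^{I_{x}}\). This is less than \((p - 1)|\Sigma|\dim S\), since \(S\) is ramified at some point of \(\Sigma\).
\end{proof}

\begin{lemma}\label{lem:split-parameters}
There exist an integer \(k_{*} \ge 1\) and a constant \(c_{0} > 0\) with the following property. For every sufficiently large multiple \(k\) of \(k_{*}\), there are at least \(c_{0}q^{k}\) elements \(a \in \FF_{q^{k}}^{\times}\) such that \(\varphi^{k}\) acts trivially on \(H^{1}_{c}(\overline{Y}_{a}, M)\).
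\end{lemma}

\begin{proof}
Consider the \(\FF_{q}\)-variety
\[
Y = \{(t, z, a) \in U \times \Af^{1} \times \mathbb{G}_{m} : z^{p} - z = at\}
\]
and the projection \(f\colon Y \to \mathbb{G}_{m}\). By~\ref{E:constructible}, the sheaf \(R^{1}f_{!}M\) is constructible, and its stalk at \(a\) is \(H^{1}_{c}(\overline{Y}_{a}, M)\). Hence it becomes constant on a connected finite \'etale covering \(V'\) of a dense open subset \(V \subseteq \mathbb{G}_{m}\). Every \(a\) in the image of \(V'(\FF_{q^{k}})\) has the required property.

Let \(\FF_{q^{k_{*}}}\) be the constant field of the curve \(V'\). By the Weil bound, \(|V'(\FF_{q^{k}})| \ge q^{k}/2\) for all large multiples \(k\) of \(k_{*}\). We may therefore take \(c_{0} = 1/(2\deg(V'/V))\).
\end{proof}

\begin{proposition}\label{prop:prime-to-p}
Let \(\lambda\) be \(\ell\)-admissible, with \(\ell \ne p\). Then there exist \(k_{*} \ge 1\) and \(c > 0\) such that
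\[
s_{W}(\lambda) \ge cq^{k}/k
\]
for every sufficiently large multiple \(k\) of \(k_{*}\) and every slope space \(W \supseteq \FF_{q^{k}}\).
\end{proposition}

\begin{proof}
The covering \(U_{W} \to U_{k}\) has \(p\)-power degree, so pullback along it is injective on cohomology with coefficients in \(S\). We may thus assume that \(W = \FF_{q^{k}}\).

Take \(k_{*}\) and \(c_{0}\) as in Lemma~\ref{lem:split-parameters}. From the elements \(a\) given there, discard those with \(\FF_{q}(a^{p - 1}) \ne \FF_{q^{k}}\); there are at most \(2pq^{k/2}\) of them. For each remaining \(a\), the \(k\) cosets \(a^{q^{i}}\FF_{p}^{\times}\) (\(0 \le i < k\)) are distinct. For large \(k\), we can therefore choose remaining elements \(a_{1}, \dots, a_{r}\), with \(r \ge c_{0}q^{k}/(2pk)\), such that all the \(rk\) cosets
\[
a_{j}^{q^{i}}\FF_{p}^{\times} \qquad (1 \le j \le r,\ 0 \le i < k)
\]
are distinct.

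By Lemma~\ref{lem:nonzero-summand}, there exists \(x_{j} \in \varepsilon_{a_{j}}H^{1}_{c}(\overline{U}_{k}, M)\) with nonzero image in \(H^{1}(\overline{U}_{k}, S)\). By~\eqref{eq:summand} and the choice of \(a_{j}\), we have \(\varphi^{k}x_{j} = x_{j}\). Hence
\[
y_{j} = x_{j} + \varphi x_{j} + \dots + \varphi^{k - 1}x_{j}
\]
is fixed by \(\varphi\). Moreover, \(\varepsilon_{a_{j}}y_{j} = x_{j}\), and \(\varepsilon_{a_{i}}y_{j} = 0\) for \(i \ne j\). Therefore the images of \(y_{1}, \dots, y_{r}\) in \(H^{1}(\overline{U}_{k}, S)\) are linearly independent.
\end{proof}

\section{Classes of \(p\)-power order}\label{sec:p-part}

For a constructible sheaf \(\cF\) of \(p\)-groups on \(\Af^{1}\) over \(\FF_{q}\) and a slope space \(W\), put
\[
H^{i}_{W}(\cF) = H^{i}_{c}\bigl(\overline{\Af}{}^{1}, h_{W}^{*}\cF\bigr).
\]
These groups are finite by~\ref{E:constructible}. They carry an action of \(A_{W}\), and an action of \(\varphi\) that is semilinear with respect to the action of \(\varphi\) on \(A_{W}\).

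\subsection{Classes of order \(p\)}\label{subsec:order-p}

In this subsection and the next, \(\cF\) is a constructible sheaf of \(\FF_{p}\)-vector spaces that is concentrated in one degree \(i\), meaning that \(H^{i'}_{c}(\overline{\Af}{}^{1}, \cF) = 0\) for \(i' \ne i\). A sheaf with finite support is concentrated in degree \(0\). By~\ref{E:cd}, a sheaf without nonzero geometric sections of finite support is concentrated in degree \(1\). We write
\[
H_{W} = H^{i}_{W}(\cF), \qquad H_{0} = H^{i}_{c}\bigl(\overline{\Af}{}^{1}, \cF\bigr), \qquad \rho = \dim H_{0}.
\]

Let \(N\) be a finite locally constant sheaf of \(\FF_{p}\)-vector spaces on \(\overline{\Af}{}^{1}\) whose monodromy group is a \(p\)-group, and put
\[
\cH(N) = H^{i}_{c}\bigl(\overline{\Af}{}^{1}, \cF \otimes N\bigr).
\]
Such an \(N\) is an iterated extension of constant sheaves, so \(\cF \otimes N\) is again concentrated in degree \(i\). Hence \(\cH\) is an exact functor, and \(\dim\cH(N) = \rho\dim N\). If \(N\) is defined over \(\FF_{q}\) and \(C\) is a finite-dimensional Galois module on which the geometric Galois group acts trivially, then
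\[
\cH(N \otimes C) = \cH(N) \otimes C,
\]
compatibly with \(\varphi\). By the projection formula, \(H_{W} = \cH(P_{W})\). In particular, the pullback \(H_{W} \to H_{W'}\) is injective for \(W \subseteq W'\).

\begin{lemma}\label{lem:free}
The module \(H_{W}\) is free of rank \(\rho\) over \(\FF_{p}[A_{W}]\), and its \(A_{W}\)-invariants are \(H_{0}\). If \(\varphi^{m}\) acts trivially on \(W\) and on \(H_{0}\), then
\[
(\varphi^{m} - 1)^{p\rho} = 0 \quad\text{on } H_{W}.
\]
\end{lemma}

\begin{proof}
Put \(R = \FF_{p}[A_{W}]\), and let \(I\) be its augmentation ideal. The invariants of \(A_{W}\) in \(P_{W}\) are the constants. Since \(\cH\) is exact, the invariants in \(H_{W}\) are \(H_{0}\). As \(R\) is the injective hull of its unique simple module, \(H_{W}\) embeds in \(R^{\oplus\rho}\). The two modules have the same dimension, so \(H_{W}\) is free. Multiplication by \(\sum_{\alpha \in A_{W}}[\alpha]\) now gives a \(\varphi\)-equivariant isomorphism
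\begin{equation}\label{eq:top}
H_{W}/IH_{W} \cong H_{0}.
\end{equation}

Under the hypothesis on \(m\), the operator \(\theta = \varphi^{m} - 1\) is \(R\)-linear, and by~\eqref{eq:top} its matrix has entries in \(I\). The Cayley--Hamilton theorem gives \(\theta^{\rho} = \sum_{j < \rho}c_{j}\theta^{j}\) with \(c_{j} \in I\). Since \(A_{W}\) has exponent dividing \(p\), every \(c \in I\) satisfies \(c^{p} = 0\). Taking \(p\)-th powers in the commutative ring \(R[\theta]\), we obtain \(\theta^{p\rho} = 0\).
\end{proof}

\begin{lemma}\label{lem:many-invariants}
Suppose that \(\rho \ge 1\) and that \(\varphi^{k}\) acts trivially on \(H_{0}\). Let \(W = \FF_{q^{k}}\), and let \(\nu_{k}\) be the number of monic irreducible polynomials of degree \(k\) over \(\FF_{q}\). Then
\[
\dim H_{W}^{\varphi} \ge \nu_{k}/p.
\]
\end{lemma}

\begin{proof}
By freeness, \eqref{eq:top}, and Lemma~\ref{lem:eigenvalues}~(i), the graded module of \(H_{W}\) for the \(I\)-adic filtration is \(H_{0} \otimes \Gamma(A_{W})\). The automorphism \(\varphi\) has \(\nu_{k}\) orbits of length \(k\) on \(A_{W} = \FF_{q^{k}}\). By Lemma~\ref{lem:eigenvalues}~(ii), the eigenvalue \(1\) of \(\varphi\) on \(H_{W}\) has algebraic multiplicity at least \(\rho k_{p}\nu_{k}\).

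By Lemma~\ref{lem:free}, \(\varphi\) is annihilated by \((X^{k} - 1)^{p\rho}\). Hence each Jordan block with eigenvalue \(1\) has size at most \(p\rho k_{p}\). The number of these blocks is therefore at least \(\nu_{k}/p\).
\end{proof}

\subsection{Removal of obstructions}\label{subsec:obstructions}

Fix an integer \(k_{0} \ge 1\), and put
\begin{equation}\label{eq:def-K}
\cK(k_{0}) = \{k_{0}\,\nu!/(\nu!)_{p} : \nu \ge 1\}.
\end{equation}
All elements of \(\cK(k_{0})\) have the same \(p\)-part, and every positive integer prime to \(p\) divides all sufficiently large elements.

By a system we mean a family of finite abelian \(p\)-groups \(Z_{W}\) with an automorphism \(\varphi\), indexed by the slope spaces, together with compatible \(\varphi\)-equivariant maps \(Z_{W} \to Z_{W'}\) for \(W \subseteq W'\). We call a system negligible for \(k_{0}\) if it has the following property. For every finite extension \(B\) of \(\FF_{q}\) and every \(\epsilon > 0\), there is a finite extension \(B'\) of \(B\) such that, for all sufficiently large \(k \in \cK(k_{0})\), the image of
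\[
(Z_{W})_{\varphi} \longrightarrow (Z_{W'})_{\varphi},
\qquad W = \FF_{q^{k}} + B, \quad W' = \FF_{q^{k}} + B',
\]
has order at most \(p^{\epsilon q^{k}/k}\). Here the sums are sums of additive subgroups of \(\Fbar\). Since \(B'\) does not depend on \(k\), the index of \(\FF_{q^{k}}\) in \(W'\) is bounded.

\begin{lemma}\label{lem:negligible-extension}
Let \(0 \to Z'_{W} \to Z_{W} \to Z''_{W} \to 0\) be an exact sequence of systems. If \(Z'\) and \(Z''\) are negligible for \(k_{0}\), then so is \(Z\).
\end{lemma}

\begin{proof}
Given \(B\) and \(\epsilon\), apply the definition to \(Z''\), \(B\), and \(\epsilon/2\) to obtain \(B_{1}\). Then apply it to \(Z'\), \(B_{1}\), and \(\epsilon/2\) to obtain \(B_{2}\). Put \(W = \FF_{q^{k}} + B\), \(W_{j} = \FF_{q^{k}} + B_{j}\), and \(Q = p^{\epsilon q^{k}/(2k)}\).

For large \(k\), the kernel of \((Z_{W})_{\varphi} \to (Z''_{W_{1}})_{\varphi}\) has index at most \(Q\). Since taking coinvariants is right exact, the image of this kernel in \((Z_{W_{1}})_{\varphi}\) comes from \((Z'_{W_{1}})_{\varphi}\). Its image in \((Z_{W_{2}})_{\varphi}\) therefore has order at most \(Q\). Hence the image of \((Z_{W})_{\varphi}\) in \((Z_{W_{2}})_{\varphi}\) has order at most \(Q^{2}\).
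\end{proof}

\begin{lemma}\label{lem:negligible}
Let \(\cF\) be as in Subsection~\ref{subsec:order-p}, and suppose that \(\varphi^{k_{0}}\) acts trivially on \(H_{0}\). Then the system \((H_{W})\) is negligible for \(k_{0}\).
\end{lemma}

\begin{proof}
We may assume that \(\rho \ge 1\). Let \(B = \FF_{q^{b}}\) and \(\epsilon > 0\) be given.

First, we choose \(B'\). Fix a power \(p^{\kappa} \ge p\rho\). For \(k \in \cK(k_{0})\), put
\[
m = k\,b_{p}\,p^{\kappa}, \qquad \Psi = \varphi^{m}.
\]
The number \(\mu = m_{p}\) does not depend on \(k\). Choose \(k_{1}\) prime to \(p\) such that
\begin{equation}\label{eq:choice-of-k1}
3\rho\mu|B| \le \epsilon q^{k_{1}},
\end{equation}
and put
\[
D = \FF_{q^{k_{1}}}, \qquad B' = \FF_{q^{bpk_{1}\mu}}, \qquad
W = \FF_{q^{k}} + B, \qquad W' = \FF_{q^{k}} + B'.
\]
Let \(k\) be so large that \(k_{1} \mid k\) and \(b \mid kb_{p}\). Then \(D \subseteq W\), and \(\varphi^{kb_{p}}\) acts trivially on \(W\) and on \(H_{0}\). By Lemma~\ref{lem:free},
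\[
\Psi - 1 = (\varphi^{kb_{p}} - 1)^{p^{\kappa}} = 0 \quad\text{on } H_{W}.
\]

Put \(E = \{a \in W' : \Psi a - a \in W\}\). This is a slope space containing \(W\). We claim that
\begin{equation}\label{eq:E-covers-D}
(\Psi - 1)E \supseteq D.
\end{equation}
Indeed, for \(\beta \in D\), take \(a \in \Fbar\) with \(\varphi^{k_{1}\mu}a = a + \beta\). Then \(\varphi^{jk_{1}\mu}a = a + j\beta\) for all \(j\). Taking \(j = p\) shows that \(a \in B'\). The integer \(u = m/(k_{1}\mu)\) is prime to \(p\), and taking \(j = u\) gives \((\Psi - 1)(a/u) = \beta\).

Next, we exhibit a large subspace of
\[
Z = H_{W} \cap (\Psi - 1)H_{W'}.
\]
For \(j \ge 1\), consider the Galois submodule
\[
Q^{j} = P_{W}^{j - 1} \cdot P_{E}^{1}, \qquad P_{W}^{j} \subseteq Q^{j} \subseteq P_{W'}^{j}.
\]
Multiplication gives a surjection \(P_{W}^{j - 1} \otimes (E/W) \to Q^{j}/P_{W}^{j}\). The operator \(\Psi\) is trivial on \(\cH(P_{W}^{j - 1}) \subseteq H_{W}\) and on \(E/W\). Since \(\cH\) is exact, \(\Psi\) is trivial on \(\cH(Q^{j})/\cH(P_{W}^{j})\). Therefore
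\begin{equation}\label{eq:lands-in-W}
(\Psi - 1)\cH(Q^{j}) \subseteq Z \cap \cH(P_{W}^{j}).
\end{equation}
By Lemma~\ref{lem:filtration}, we have
\[
\cH(P_{W}^{j})/\cH(P_{W}^{j - 1}) = H_{0} \otimes \gr_{W}^{j} \subseteq H_{0} \otimes \gr_{W'}^{j}.
\]
The image of \(\cH(Q^{j})\) in \(H_{0} \otimes \gr_{W'}^{j}\) is \(H_{0} \otimes (\gr_{W}^{j - 1} \cdot E)\). For \(v \in H_{0}\), \(w \in \gr_{W}^{j - 1}\), and \(a \in E\), we have
\[
(\Psi - 1)(v \otimes wa) = v \otimes w\,(\Psi a - a).
\]
By~\eqref{eq:E-covers-D} and~\eqref{eq:lands-in-W}, the image of \(Z \cap \cH(P_{W}^{j})\) in \(H_{0} \otimes \gr_{W}^{j}\) thus contains \(H_{0} \otimes (\gr_{W}^{j - 1} \cdot D)\). Consequently, \(H_{W}/Z\) has a \(\varphi\)-stable filtration whose graded module is a quotient of \(H_{0} \otimes \Gamma(W/D)\).

Finally, we count. Since \(Z \subseteq (\varphi - 1)H_{W'}\), the image of \((H_{W})_{\varphi}\) in \((H_{W'})_{\varphi}\) is a quotient of \((H_{W}/Z)_{\varphi}\). Its dimension is therefore at most the algebraic multiplicity of the eigenvalue \(1\) on \(H_{0} \otimes \Gamma(W/D)\). The length of each orbit of \(\varphi\) on \(W/D\) divides \(m\). By Lemma~\ref{lem:eigenvalues}~(ii), this multiplicity is at most \(\rho\mu\) times the number of orbits.

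The condition \(a^{q^{e}} - a \in D\) has \(q^{e}|D|\) solutions in \(\Fbar\), so \(\varphi^{e}\) fixes at most \(q^{e}\) elements of \(W/D\). Hence there are at most \(2q^{k/2}\) orbits of length at most \(k/2\). Since \(|W| \le |B|q^{k}\), the total number of orbits is at most
\[
2q^{k/2} + \frac{2|B|q^{k}}{kq^{k_{1}}} \le \frac{3|B|q^{k}}{kq^{k_{1}}}
\]
for large \(k\). By~\eqref{eq:choice-of-k1}, the image has dimension at most \(\epsilon q^{k}/k\).
\end{proof}

\subsection{Lifting the classes}

\begin{proposition}\label{prop:p-part}
Let \(\lambda\colon M \to S\) be \(p\)-admissible. Then there exists \(k_{*} \ge 1\) with the following property. For every multiple \(k_{0}\) of \(k_{*}\), there is a finite extension \(B\) of \(\FF_{q}\) such that
\[
s_{W}(\lambda) \ge \frac{q^{k}}{4pk}
\]
for every sufficiently large \(k \in \cK(k_{0})\) and every slope space \(W \supseteq \FF_{q^{k}} + B\).
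\end{proposition}

\begin{proof}
Let \(j\colon U \to \Af^{1}\) be the inclusion, and put \(N = \ker\lambda\) and \(\cG = j_{*}S/j_{!}S\). The sheaf \(\cG\) has finite support, so it is concentrated in degree \(0\). The sheaves \(j_{*}S\) and \(j_{!}(p^{i}N/p^{i + 1}N)\) (\(i \ge 0\)) are concentrated in degree \(1\). Choose \(k_{*}\) such that \(\varphi^{k_{*}}\) acts trivially on the space \(H_{0}\) attached to each of these sheaves, and let \(k_{0}\) be a multiple of \(k_{*}\).

By~\ref{E:cd} and the vanishing of \(H^{0}_{c}\), the functor \(H^{1}_{W}(j_{!}(\,\cdot\,))\) is exact on finite locally constant sheaves of \(p\)-groups. We thus have exact sequences of systems
\begin{gather*}
0 \longrightarrow H^{1}_{W}(j_{!}N) \longrightarrow H^{1}_{W}(j_{!}M) \longrightarrow H^{1}_{W}(j_{!}S) \longrightarrow 0, \\
0 \longrightarrow H^{0}_{W}(\cG) \longrightarrow H^{1}_{W}(j_{!}S) \longrightarrow H^{1}_{W}(j_{*}S) \longrightarrow 0.
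\end{gather*}
Let \(Z_{W}\) be the kernel of the surjection \(H^{1}_{W}(j_{!}M) \to H^{1}_{W}(j_{*}S)\). It is an iterated extension of \(H^{0}_{W}(\cG)\) and the groups \(H^{1}_{W}(j_{!}(p^{i}N/p^{i + 1}N))\). By Lemmas~\ref{lem:negligible-extension} and~\ref{lem:negligible}, the system \((Z_{W})\) is negligible for \(k_{0}\). Let \(B\) be the field obtained by applying the definition to \(\FF_{q}\) and \(\epsilon = 1/(5p)\). Since \(H^{1}_{W}(j_{!}M) = H^{1}_{c}(\overline{U}_{W}, M)\), the snake lemma gives an exact sequence
\begin{equation}\label{eq:obstruction}
H^{1}_{c}(\overline{U}_{W}, M)^{\varphi} \longrightarrow H^{1}_{W}(j_{*}S)^{\varphi} \longrightarrow (Z_{W})_{\varphi},
\end{equation}
which is compatible with pullback.

The module \(S\) is unramified at \(\infty\) and ramified at some other place. By~\eqref{eq:boundary-infinity}, the sheaf \(j_{*}S\) has \(\rho \ge 1\). Let \(k \in \cK(k_{0})\) be large, and put \(W_{0} = \FF_{q^{k}}\). Since \(\nu_{k} \ge q^{k}/(2k)\), Lemma~\ref{lem:many-invariants} gives
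\[
\dim H^{1}_{W_{0}}(j_{*}S)^{\varphi} \ge \frac{q^{k}}{2pk}.
\]

Let \(W \supseteq W_{0} + B\). The space \(H^{1}_{W_{0}}(j_{*}S)^{\varphi}\) injects into \(H^{1}_{W}(j_{*}S)^{\varphi}\), and its image in \((Z_{W})_{\varphi}\) has dimension at most \(q^{k}/(5pk)\). Hence the image of the first map in~\eqref{eq:obstruction} has dimension at least \(3q^{k}/(10pk)\).

Since \(h_{W}\) is \'etale, \(h_{W}^{*}j_{*}S\) is the direct image of \(S\) from \(U_{W}\). By~\eqref{eq:boundary-infinity}, the kernel of \(H^{1}_{W}(j_{*}S) \to H^{1}(\overline{U}_{W}, S)\) has dimension at most \(\dim S\). Therefore
\[
s_{W}(\lambda) \ge \frac{3q^{k}}{10pk} - \dim S \ge \frac{q^{k}}{4pk}
\]
for large \(k\).
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:base-change}, and~\ref{thm:modules}}\label{sec:proofs}

We first combine the results of the two preceding sections.

\begin{proposition}\label{prop:all-primes}
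Let \(\lambda_{1}, \dots, \lambda_{m}\) be surjections of Galois modules, each admissible for some prime. Then there exist \(c > 0\) and slope spaces \(W\) with \(|W|\) arbitrarily large such that
\[
s_{W}(\lambda_{i}) \ge c\,\frac{|W|}{\log|W|} \qquad (1 \le i \le m).
\]
\end{proposition}

\begin{proof}
Let \(k_{0}\) be a common multiple of the integers \(k_{*}\) given by Propositions~\ref{prop:prime-to-p} and~\ref{prop:p-part}. Let \(B\) be a finite extension of \(\FF_{q}\) containing the fields given by Proposition~\ref{prop:p-part} for this \(k_{0}\). Take \(W = \FF_{q^{k}} + B\), with \(k \in \cK(k_{0})\) large. Each \(s_{W}(\lambda_{i})\) is at least a positive constant times \(q^{k}/k\), and \(q^{k} \le |W| \le |B|q^{k}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base-change}]
Let \(K\) be one of the given fields, and let \(\ell^{e}\) be a prime power exactly dividing \(n\). Let \(\pi\colon V \to U\) be the \'etale covering defined by \(K\) over a dense open subset \(U \subseteq \Af^{1}\), and consider the reduction map
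\[
\lambda\colon M = \pi_{*}(\ZZ/\ell^{e}\ZZ) \longrightarrow S = \pi_{*}(\ZZ/\ell\ZZ).
\]
The module \(M\) is unramified at \(\infty\). Since \(K/F\) is geometric of degree at least \(2\), it is ramified at some place, and so is the permutation module \(S\). Thus \(\lambda\) is \(\ell\)-admissible.

Let \(X_{W}\) be the smooth projective curve with function field \(K_{W}\), and let \(V_{W} \subseteq X_{W}\) be the inverse image of \(U_{W}\). The map in~\eqref{eq:def-s} factors as
\[
H^{1}_{c}(\overline{V}_{W}, \ZZ/\ell^{e}\ZZ)^{\varphi}
\to H^{1}(\overline{X}_{W}, \ZZ/\ell^{e}\ZZ)^{\varphi}
\to H^{1}(\overline{X}_{W}, \ZZ/\ell\ZZ)^{\varphi}
\to H^{1}(\overline{V}_{W}, \ZZ/\ell\ZZ).
\]
By~\ref{E:cft} and~\eqref{eq:rank}, the image of the middle map has dimension \(\rk_{\ell^{e}}\Cl^{0}(K_{W})\). Hence
\[
\rk_{\ell^{e}}\Cl^{0}(K_{W}) \ge s_{W}(\lambda).
\]
We apply Proposition~\ref{prop:all-primes} to the finitely many maps \(\lambda\) obtained in this way and take \(h = h_{W}\).
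\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A local function field has a separable extension with any given ramification index and residue degree, and every \'etale algebra over it is generated by one element. Choose distinct places \(v_{1}, v_{2}, v_{3}\) of \(F\) other than \(0\) and \(\infty\). By weak approximation and Krasner's lemma, there is a monic separable polynomial \(f \in F[Y]\) of degree \(d\) with the following local behavior.
\begin{itemize}
\item At \(t = 0\), its irreducible factors define extensions with ramification indices and residue degrees \((e_{1}, f_{1}), \dots, (e_{s}, f_{s})\).
\item At \(\infty\), it is a product of linear factors.
\item At \(v_{1}\), it is irreducible.
\item At \(v_{2}\), it is the product of a linear factor and an irreducible factor.
\item At \(v_{3}\), it is the product of \(d - 2\) linear factors and a quadratic factor defining a ramified extension.
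\end{itemize}
The conditions at \(v_{1}\), \(v_{2}\), and \(v_{3}\) show that the Galois group of \(f\) is doubly transitive and contains a transposition, so it is \(S_{d}\). This transposition lies in an inertia group. Hence the image of the geometric Galois group, being normal, is also \(S_{d}\). Thus the splitting field \(L\) of \(f\) is a geometric extension of \(F\), and it is unramified at \(\infty\).

Apply Theorem~\ref{thm:base-change} to \(K = F[Y]/(f)\), with \(h = h_{W}\) as in its proof. By Lemma~\ref{lem:base-change}~(ii), applied to \(K\) and to \(L\), the field \(K_{W}\) has degree \(d\) over \(\FF_{q}(T)\), and its Galois closure has group \(S_{d}\). By the same lemma, the place \(T = 0\) has the prescribed decomposition, and the ratio of the genus \(g\) of \(K_{W}\) to \(|W|\) tends to a positive constant. Replacing \(T\) by \(1/T\), we obtain (i), (ii), and the bound for \(\Cl^{0}(K_{W})\).

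The ideal class group in (iii) is the quotient of the divisor class group by the classes of the \(s\) infinite places. The kernel of the map from \(\Cl^{0}(K_{W})\) to this group is generated by at most \(s - 1\) elements. Hence its \(n\)-rank is at least \(\rk_{n}\Cl^{0}(K_{W}) - (s - 1)\), and (iii) follows after decreasing \(c\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
Since \(M \ne 0\) and \(M_{G} = 0\), the group \(G\) is nontrivial. By Lemma~\ref{lem:unramified-infinity} in the appendix, there is a geometric Galois extension \(L/F\) with group \(G\) that is unramified at \(\infty\). Let \(V \to U\) be the corresponding \'etale covering of a dense open subset of \(\Af^{1}\). We regard \(G\)-modules as Galois modules through \(L\).

Let \(\lambda\colon M \to S\) be a surjection onto a simple module, and let \(\ell\) be the prime with \(\ell S = 0\). Let \(\lambda_{\ell}\) be the restriction of \(\lambda\) to the \(\ell\)-primary part \(M_{\ell}\) of \(M\). Since \(M_{G} = 0\), the group \(G\) acts nontrivially on \(S\). As \(L/F\) is geometric, \(S\) is ramified at some place. Thus \(\lambda_{\ell}\) is \(\ell\)-admissible.

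By Lemma~\ref{lem:base-change}, \(L_{W}/\FF_{q}(T)\) is a geometric Galois extension with group \(G\). Define \(V_{W} \subseteq X_{W}\) as in the proof of Theorem~\ref{thm:base-change}. The sheaf \(M_{\ell}\) becomes constant on \(V_{W}\). Hence pullback and~\ref{E:cft} give a map
\[
H^{1}_{c}(\overline{U}_{W}, M_{\ell})^{\varphi}
\longrightarrow \bigl(H^{1}(\overline{X}_{W}, M_{\ell})^{\varphi}\bigr)^{G}
= \Hom_{G}\bigl(\Cl^{0}(L_{W}), M_{\ell}\bigr).
\]
Suppose that a class maps to \(f\) with \(\lambda \circ f = 0\). Then its image in \(H^{1}(\overline{U}_{W}, S)\) becomes zero on \(\overline{V}_{W}\), so it lies in \(H^{1}(G, S)\) by the inflation--restriction sequence. Therefore
\[
\dim_{\FF_{\ell}}\bigl\{\lambda \circ f : f \in \Hom_{G}(\Cl^{0}(L_{W}), M)\bigr\}
\ge s_{W}(\lambda_{\ell}) - \dim H^{1}(G, S).
\]

Up to isomorphism, there are only finitely many maps \(\lambda\). By Proposition~\ref{prop:all-primes}, there exist \(c_{1} > 0\) and arbitrarily large \(W\) such that the hypothesis of Lemma~\ref{lem:surjection} holds for \(C = \Cl^{0}(L_{W})\) with \(\log Q = c_{1}|W|/\log|W|\). That lemma gives a surjection onto \(M^{\oplus r}\) with \(r \ge c_{2}\log Q\), where \(c_{2} > 0\) depends only on \(G\) and \(M\). The genus formula in Lemma~\ref{lem:base-change}~(ii) completes the proof.
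\end{proof}

\section{Two applications}\label{sec:applications}

We first consider class field towers. Let \(K\) be a global function field, let \(\cO\) be its ring of integers with respect to a nonempty finite set of places, and let \(\ell\) be a prime. If
\[
\rk_{\ell}\Cl(\cO) \ge 2 + 2\sqrt{\dim_{\FF_{\ell}}(\cO^{\times} \otimes \FF_{\ell}) + 1},
\]
then, by the theorem of Golod and Shafarevich, \(K\) has an infinite unramified \(\ell\)-extension in which these places split completely \cite[\S2]{Schoof1992}.

\begin{corollary}\label{cor:towers}
Fix \(q\), a degree \(d \ge 2\), a decomposition type of the infinite place, and a prime \(\ell\). Then infinitely many fields satisfying conditions \textrm{(i)} and \textrm{(ii)} of Theorem~\ref{thm:main} have an infinite unramified \(\ell\)-extension in which all the infinite places split completely.
\end{corollary}

\begin{proof}
There are at most \(d\) infinite places, so \(\cO^{\times}\) is generated by at most \(d\) elements. It suffices to take \(n = \ell\) and \(g\) large in Theorem~\ref{thm:main}.
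\end{proof}

Next, we consider several fields at once. Iizuka conjectured that there are arbitrarily long runs of consecutive integers \(D, D + 1, \dots, D + m\) whose square roots generate real (or imaginary) quadratic fields with class numbers all divisible by a given prime \cite{Iizuka2018}. Over \(\FF_{q}[T]\), we can treat all constant shifts simultaneously, with arbitrarily large rank.

\begin{corollary}\label{cor:tuples}
Let \(q\) be odd, and let \(n \ge 2\) and \(r \ge 1\). Then there exist polynomials \(D \in \FF_{q}[T]\) of arbitrarily large degree such that, for every \(a \in \FF_{q}\), the polynomial \(D + a\) is square-free and the ideal class group of \(\FF_{q}[T, \sqrt{D + a}]\) contains \((\ZZ/n\ZZ)^{\oplus r}\). We may require the infinite place to be split in all of these quadratic fields, or to be inert in all of them.
\end{corollary}

\begin{proof}
Let \(\gamma \in \FF_{q}^{\times}\) be a square in the split case and a non-square in the inert case. Put \(w = \gamma t^{2p} + t\). Each \(w + a\) has even degree and derivative \(1\). Hence the fields \(F(\sqrt{w + a})\) are geometric quadratic extensions of \(F\), unramified at \(\infty\).

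Apply Theorem~\ref{thm:base-change} to these \(q\) fields, and put \(D = w(h(T))\). Then \(D + a\) has even degree and leading coefficient \(\gamma\), and its derivative is a nonzero constant. This gives the square-freeness and the behavior at infinity. Passing from the divisor classes of degree zero to the ideal class group lowers the \(n\)-rank by at most \(1\).
\end{proof}

\appendix
\section{Removing the ramification at infinity}\label{app:infinity}

The following elementary reduction was used in the proof of Theorem~\ref{thm:modules}.

\begin{lemma}\label{lem:unramified-infinity}
Let \(L_{0}/\FF_{q}(x)\) be a geometric Galois extension with group \(G\). Then there exists a geometric Galois extension of \(\FF_{q}(t)\) with group \(G\) that is unramified at \(\infty\).
\end{lemma}

\begin{proof}
Put \(E_{0} = \FF_{q}((x))\), and let \(E_{1}\) be the compositum of the maximal unramified extension of \(E_{0}\) and a completion of \(L_{0}\) above \(x = 0\). Let \(E\) be the fixed field of a lift of Frobenius to \(\Gal(E_{1}/E_{0})\). Then \(E/E_{0}\) is finite, separable, and totally ramified, and \(E_{1}/E\) is unramified.

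Write \(E = \FF_{q}((y))\) and \(x = u(y)\) with a power series \(u\). By separability, \(u' \ne 0\). Choose a polynomial \(u_{1}\) over \(\FF_{q}\), of prime degree greater than \(|G|\), that agrees with \(u\) to a sufficiently high order. By Hensel's lemma, \(E\) has a uniformizer \(y_{1}\) with \(u_{1}(y_{1}) = x\).

The completion of \(\FF_{q}(y_{1})\) at \(y_{1} = 0\) is \(E\), so \(L_{0}(y_{1})/\FF_{q}(y_{1})\) is unramified at this place. Since \([\Fbar(y_{1}):\Fbar(x)]\) is prime to \(|G|\), this extension is geometric with group \(G\). It remains to put \(t = 1/y_{1}\).
\end{proof}

\end{document}
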